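\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
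\newcommand{\qq}{\mathfrak{q}}
\newcommand{\de}{\partial}
\newcommand{\debar}{\overline{\partial}}
\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bl}{\boldsymbol{l}}
\newcommand{\Art}{\mathbf{Art}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[A relative Bogomolov--Tian--Todorov theorem]{Local period maps of proper
morphisms and a relative Bogomolov--Tian--Todorov theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an $L_\infty$ period map for proper K\"ahler morphisms, and deduce that
a proper map from a K\"ahler manifold with torsion canonical bundle to a Stein manifold
has unobstructed deformations, whatever its singular fibres.
This extends the Bogomolov--Tian--Todorov theorem to holomorphically convex manifolds
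with $H^1(\Oh)=0$ and to crepant resolutions of arbitrary singularities.
It also shows that a Calabi--Yau degeneration with smooth total space lies on a
nonsingular component of the Kuranishi space of its central fibre, and that every
projective crepant resolution of an affine variety is a complete intersection in a
rigid one.
\end{abstract}

\maketitle

\section*{Introduction}

We first explain informally where the results come from. A deformation of a compact
K\"ahler manifold $X$ leaves the de Rham complex unchanged and moves the Hodge filtration
inside it. As shown by Fiorenza and Manetti \cite{FM}, and made explicit by Bandiera and
Manetti \cite{BM}, this motion is induced by an $L_\infty$ morphism from the
Kodaira--Spencer algebra $KS_X$ to the DG-Lie algebra of a Grassmannian. The target is
homotopy abelian, because the Hodge to de Rham spectral sequence degenerates. If $X$ has a
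holomorphic volume form, the morphism is injective in cohomology, and so $KS_X$ is homotopy
abelian too. This is the proof given in \cite{IM} of the theorem of Bogomolov, Tian and
Todorov \cite{Bog,Tian,Tod}: compact Calabi--Yau manifolds have unobstructed deformations.

Many Calabi--Yau manifolds are not compact, but only proper over a Stein or affine base.
Crepant resolutions and total spaces of degenerations are the basic examples. For them the
argument breaks down: the space $H^1(X,\Theta_X)$ is often infinite dimensional, de Rham
cohomology does not detect it, and the spectral sequence does not degenerate. Even the
conclusion may fail, as it does for the product of a two dimensional torus with $\C$.

Our approach is to deform $X$ together with a proper map
$f=(f_1,\ldots,f_N)\colon X\to\C^N$, and to replace the de Rham complex with
\[ V=A_X^{*,*}[u_1,\ldots,u_N],\qquad D=d+\sum_j u_j\,df_j\wedge{}\,,\]
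which computes the direct image of $\Oh_X$ as a $\mathcal D$-module. A deformation of $f$
leaves $V$ unchanged and moves its Hodge filtration. This gives a period map for $f$
(Theorem~\ref{thm.period}). When $X$ has a volume form, the second graded piece of the
filtration is exactly the complex that controls the deformations of $f$.

The main result of the paper (Theorem~\ref{thm.main}) follows:
\emph{a proper holomorphic map from a K\"ahler manifold with torsion canonical bundle to a
Stein manifold has unobstructed deformations with fixed target}. For maps to $\C^N$ the
controlling DG-Lie algebra is homotopy abelian. The map need not be flat, surjective or
algebraic, and nothing is assumed about its fibres or its behaviour at infinity. The
hypotheses on $X$ are needed only locally over the target, and the K\"ahler condition only
up to modification. When the target is a point we recover the classical theorem.

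We give three applications. The first (Theorem~\ref{thm.convex}) is that
\emph{every holomorphically convex K\"ahler manifold with torsion canonical bundle and
$H^1(\Oh)=0$ has unobstructed deformations, and so does every crepant resolution of a normal
Stein space or affine variety}. For crepant resolutions of isolated singularities this goes
back to Gross \cite[Prop.~3.4]{Gross}; see also Friedman and Laza \cite{FLlocal}. Other
noncompact versions of the classical theorem use additional structure, such as a symplectic
form \cite{KV,Nam} or a tame compactification of a Landau--Ginzburg model \cite{KKP}.
Since the singularities need not be isolated, our statement also contains the theorem of
Sano \cite{Sano} on weak Fano manifolds, together with its relative version.

The second application concerns compact singular Calabi--Yau spaces, which can be
obstructed \cite{GrossObs}. They are known to be unobstructed under restrictions on the
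singularities: for instance for $1$-Du Bois local complete intersections \cite{FLhigher},
for strictly $1$-Du Bois canonical singularities \cite{Ning}, and for isolated Du Bois
complete intersections when $H^1(\Oh)=0$ \cite{Fri25}. There is also a logarithmic theory,
for normal crossings and their generalizations \cite{KN,CLM,FP,FZ}. We prove
(Theorem~\ref{thm.component}) that \emph{if a compact complex space has a one parameter
smoothing whose total space is a K\"ahler manifold with torsion canonical bundle, then the
corresponding component of its Kuranishi space is nonsingular}. The space may be
nonreduced, and its singularities need be neither isolated nor log canonical. For
semistable degenerations of K3 surfaces this is due to Friedman \cite{Fri83}.

The third application (Theorem~\ref{thm.rigid}) produces algebraic families:
\emph{every projective crepant resolution $X$ of an affine variety is a complete intersection
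in a crepant resolution $\sX$ with $H^1(\sX,\Theta_{\sX})=0$, and all infinitesimal
deformations of $X$ are obtained by moving it inside $\sX$}. Thus a single variety governs
a deformation problem that is usually infinite dimensional. For Du Val singularities one can
take for $\sX$ the simultaneous resolution of Brieskorn and Grothendieck \cite{Bri}.

The Hodge theory behind these results is the degeneration of the spectral sequence of $V$.
This is Saito's strictness theorem, proved in \cite{Sai88} for projective maps and in
\cite{Sai22,Moc} for K\"ahler maps. In Section~\ref{sec.degeneration} we give a short proof,
which seems to be new and uses neither Hodge modules nor asymptotic Hodge theory. It rests on
the observation that, over a ball, the truncations of $V$ are de Rham complexes of polarized
variations of Hodge structure.

\section{Review of Cartan homotopies and K\"ahler identities with coefficients}

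We work over $\C$; manifolds are second countable and of pure dimension. We write $\Art$ for
the category of local Artin $\C$-algebras with residue field $\C$. A functor on $\Art$ is
\emph{smooth}, or \emph{unobstructed}, if it takes surjections to surjections.

We use the conventions of \cite[Section~1]{BM}. For a complex manifold $X$ we have
$KS_X=(A_X^{0,*}(\Theta_X),-\debar,[-,-])$. Contraction with $\xi\in A_X^{0,p}(\Theta_X)$ is a
derivation $\bi_\xi$ of $A_X^{*,*}$ of bidegree $(-1,p)$. With $\bl_\xi=[\de,\bi_\xi]$, one has
\begin{equation}\label{equ.cartan}
[\bi_\xi,\bi_\eta]=0,\qquad [\debar,\bi_\xi]=\bi_{\debar\xi},\qquad
[\bi_\xi,\bl_\eta]=\bi_{[\xi,\eta]}.
\end{equation}

Let $(L,\delta)$ be a DG-Lie algebra and $(V,D)$ a complex. A linear map
$\bi\colon L\to\Hom^*(V,V)$ of degree $-1$ is a \emph{Cartan homotopy}, with \emph{boundary}
$\bl_x=[D,\bi_x]+\bi_{\delta x}$, if $[\bi_x,\bi_y]=0$ and $[\bi_x,\bl_y]=\bi_{[x,y]}$ for all
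$x,y\in L$. The next statement requires no finiteness assumption.

\begin{proposition}[\cite{FM,BM}]\label{prop.formal}
Suppose that the boundary of a Cartan homotopy $\bi$ preserves a subcomplex $F\subset V$, and
that $H^*(F)\to H^*(V)$ is injective. Then there is an $L_\infty$ morphism
\[ L\longrightarrow \Hom^*(H^*(F),H^*(V/F))[-1],\]
whose target has trivial differential and bracket, and which sends the class of a cocycle $x$
to the map induced by $\bi_x\colon F\to V/F$.
\end{proposition}

\begin{proof}
Choose a graded complement $C$ of $F$, with projection $P\colon V\to C$. The split formal
period map of \cite[Section~6]{BM} is an $L_\infty$ morphism $L\to\Hom^*(F,C)[-1]$ with linear
part $x\mapsto P\bi_x|_F$. The target is the complex $\Hom^*(F,V/F)[-1]$, and its bracket is the
commutator of the product $(\phi,\psi)\mapsto\phi D\psi$, where $\phi$ is extended by zero on
$C$. Since $H^*(F)\to H^*(V)$ is injective, $C$ can be chosen to be a subcomplex. Then
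$\phi D\psi=0$ and the target is abelian. It remains to project it onto its cohomology.
\end{proof}

A DG-Lie algebra $L$ is \emph{homotopy abelian} if it is quasi-isomorphic to one with trivial
bracket. In this case $\Def_L(B)\cong H^1(L)\otimes\mm_B$, so $\Def_L$ is smooth. We shall use
the following standard criterion, cf.\ \cite{IM,IacBTT}.

\begin{lemma}\label{lem.abelian}
If a family of $L_\infty$ morphisms from $L$ to homotopy abelian DG-Lie algebras $M_\alpha$
induces an injective map $H^*(L)\to\prod_\alpha H^*(M_\alpha)$, then $L$ is homotopy abelian.
\end{lemma}

\begin{proof}
We may assume that each $M_\alpha$ has trivial differential and bracket. The composition of
$L\to\prod M_\alpha$ with a linear projection onto the image of $H^*(L)$ is then an $L_\infty$
quasi-isomorphism.
\end{proof}

Let now $Y$ be a complex manifold of dimension $n$. A \emph{polarized variation of Hodge
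structure} on $Y$ is a smooth complex vector bundle $E=\bigoplus_a E_a$, with a flat connection
$\nabla$ and a flat Hermitian form $Q$, subject to the following conditions. The $E_a$ are
$Q$-orthogonal, the form $(-1)^aQ$ is positive definite on $E_a$, and
\[ \nabla A^0(E_a)\subset A^{1,0}(E_a\oplus E_{a+1})\oplus A^{0,1}(E_a\oplus E_{a-1}).\]
We give $E$ the Hodge metric $\bigoplus_a(-1)^aQ|_{E_a}$, and set
\[ W_w=\bigoplus_p A_Y^{p,*}(E_{w-n+p}).\]
Then $\nabla=\nabla'+\nabla''$, with $\nabla'W_w\subset W_{w-1}$ and $\nabla''W_w\subset W_w$.
For a K\"ahler metric on $Y$, Deligne's extension of the K\"ahler identities gives the equality
of Laplacians
\begin{equation}\label{equ.laplace}
\Delta_\nabla=2\Delta_{\nabla''},
\end{equation}
see \cite[Section~2]{Zuc} or \cite[Section~2]{Sim}. This is a local identity.

\begin{lemma}\label{lem.harmonic}
Suppose that the K\"ahler metric is complete, and let $\alpha\in W_w$ be square integrable, with
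$\nabla''\alpha=0$. Then there is $\gamma\in W_w$ such that $\nabla\gamma=0$ and
$\alpha-\gamma=\lim\nabla''\beta_\nu$ in $L^2$, for some $\beta_\nu$ in the space of square
integrable sections of the bundle underlying $W_w$.
\end{lemma}

\begin{proof}
Consider the maximal closed extension of $\nabla''$ on this Hilbert space, and let $\gamma$ be
the component of $\alpha$ orthogonal to the closure of its image. Both $\nabla''$ and its formal
adjoint annihilate $\gamma$. Hence $\gamma$ is smooth, and $\Delta_\nabla\gamma=0$ by
\eqref{equ.laplace}. For a real test function $\chi$, the equation
$(\Delta_\nabla\gamma,\chi^2\gamma)=0$ gives
\[ \|\chi\nabla\gamma\|^2+\|\chi\nabla^*\gamma\|^2\le
2\sup|d\chi|\;\|\gamma\|\,\big(\|\chi\nabla\gamma\|+\|\chi\nabla^*\gamma\|\big).\]
By completeness we may take $\chi=1$ on any given compact set, with $\sup|d\chi|$ arbitrarily
small. Therefore $\nabla\gamma=0$.
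\end{proof}

\section{Infinitesimal deformations of maps and twisted de Rham complexes}\label{sec.maps}

Let $X$ be a complex manifold of dimension $n$ and $f\colon X\to S$ a holomorphic map. A
deformation of $f$ over $B\in\Art$ is a deformation $X_B$ of $X$ together with a morphism
$X_B\to S$ that extends $f$. The isomorphism classes form a functor $\Def_f$. In this section and
the next, $S$ is open in $\C^N$, so that extending $f$ means lifting its components
$f_1,\ldots,f_N$.

The operators $\bl_\xi$ make $(A_X^{0,*},\debar)$ a DG module over $KS_X$. In the semidirect
product of $KS_X$ with $(A_X^{0,*})^N[-1]$, the pair $(0,f)$ is a Maurer--Cartan element. Twisting
the differential by it, we obtain a DG-Lie algebra $KS_f$. Explicitly,
\[ KS_f^p=A_X^{0,p}(\Theta_X)\oplus (A_X^{0,p-1})^N,\]
and for $x=(\xi,g)$ of degree $p$ and $y=(\eta,h)$ of degree $q$,
\begin{equation}\label{equ.KSf}
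\begin{split}
\delta x&=(-\debar\xi,\,-\debar g-\bl_\xi f),\\
[x,y]&=\big([\xi,\eta],\,(-1)^p\bl_\xi h-(-1)^{(p-1)q}\bl_\eta g\big).
\end{split}
\end{equation}
Up to signs, $KS_f$ is the Dolbeault resolution of the complex
$\Theta_f=[\Theta_X\xrightarrow{df}\Oh_X^N]$, placed in degrees $0$ and $1$.

\begin{lemma}
The DG-Lie algebra $KS_f$ controls $\Def_f$.
\end{lemma}

\begin{proof}
The Maurer--Cartan equation for $(\xi,g)\in KS_f^1\otimes\mm_B$ reads
\[ \debar\xi=\tfrac12[\xi,\xi],\qquad (\debar+\bl_\xi)(f+g)=0.\]
A solution of the first equation defines a deformation $X_\xi$, whose structure sheaf is the kernel
of $\debar+\bl_\xi$ on smooth $B$-valued functions. Every deformation of $X$ arises in this way, and
the isomorphisms are induced by the operators $e^{\bl_a}$, $a\in KS_X^0\otimes\mm_B$; see
\cite[Section~2]{BM} and \cite{IacPhD}. The second equation says that $f+g$ lifts $f$ to $X_\xi$.
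Finally, the gauge action of $e^a$ takes $f+g$ to $e^{\bl_a}(f+g)$.
\end{proof}

Let $u_1,\ldots,u_N$ be commuting variables of cohomological degree $0$, and let $\C[u]_a$ be the
space of homogeneous polynomials of degree $a$. The \emph{twisted de Rham complex} of $f$ is
\[ V=A_X^{*,*}\otimes\C[u],\qquad D=\de+D'',\qquad D''=\debar+\sum_j u_j\,df_j .\]
Here and below a form acts by left multiplication. We have $V=\bigoplus_{w\ge0}V_w$, where
\[ V_w=\bigoplus_p A_X^{p,*}\otimes\C[u]_{w-n+p},\qquad D''V_w\subset V_w,\qquad
\de V_w\subset V_{w-1}.\]
The \emph{Hodge filtration} consists of the subcomplexes $F_w=V_0\oplus\cdots\oplus V_w$, and
$F_w/F_{w-1}=(V_w,D'')$. The first two graded pieces are
\begin{equation}\label{equ.pieces}
V_0=A_X^{n,*},\qquad V_1=A_X^{n-1,*}\oplus\bigoplus_j u_jA_X^{n,*}.
\end{equation}
For $N=0$ we get $F_w=A_X^{\ge n-w,*}$, the usual Hodge filtration.

\begin{lemma}\label{lem.cartan}
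For $x=(\xi,g)\in KS_f$, put $\bi_x=\bi_\xi+\sum_j u_jg_j$. Then
\begin{equation}\label{equ.chain}
[D'',\bi_x]=-\bi_{\delta x},
\end{equation}
and $\bi$ is a Cartan homotopy with boundary $\bl_x=\bl_\xi+\sum_ju_j\,\de g_j$. Moreover
$\bi_xV_w\subset V_{w+1}$ and $\bl_xV_w\subset V_w$.
\end{lemma}

\begin{proof}
Let $x,y$ be as in \eqref{equ.KSf}. For $a\in A_X^{0,*}$ we have $\bi_\xi a=0$, and hence
$\bi_\xi\de a=(-1)^p\bl_\xi a$. Since $\bi_\xi$ and $\bl_\eta$ are derivations, we obtain the
identities of operators
\begin{align*}
[\bi_\xi,h_j]&=0,& [df_j,\bi_\xi]&=\bl_\xi(f_j),\\
[\bi_\xi,\de h_j]&=(-1)^p\bl_\xi(h_j),& [g_j,\bl_\eta]&=-(-1)^{(p-1)q}\bl_\eta(g_j).
\end{align*}
Together with \eqref{equ.cartan}, the first line gives $[\bi_x,\bi_y]=0$ and \eqref{equ.chain}. The
boundary is therefore $[\de,\bi_x]$, which is the stated operator. The second line gives
$[\bi_x,\bl_y]=\bi_{[x,y]}$. The last assertion follows from the definition of $V_w$.
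\end{proof}

\section{Degeneration of the twisted de Rham complex}\label{sec.degeneration}

\begin{definition}
A proper holomorphic map $f$ from a manifold $X$ to a complex space $S$ is \emph{of K\"ahler type} if
$S$ is covered by open sets $U$ for which there is a proper modification $X'\to f^{-1}(U)$, with $X'$
a K\"ahler manifold.
\end{definition}

The aim of this section is to prove the following form of Saito's strictness theorem
\cite{Sai88,Sai22}.

\begin{theorem}\label{thm.strict}
Let $S\subset\C^N$ be a Stein open set and let $f\colon X\to S$ be of K\"ahler type. Then
$H^*(F_{w-1})\to H^*(F_w)$ is injective for every $w$.
\end{theorem}

We shall represent cohomology classes by harmonic forms over a small ball. For direct images of the
canonical bundle this method is due to Takegoshi \cite{Tak95}. To reach the whole filtration we need
the following coefficients. Let $\ball\subset\C^N$ be the unit ball, and put $\rho=1-|z|^2$.

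\begin{lemma}\label{lem.ball}
For $k\ge0$, let $E$ be the trivial bundle on $\ball$ with fibre $\C[u]/(u)^{k+1}$ and connection
$\nabla=d+\sum u_j\,dz_j$. It underlies a polarized variation of Hodge structure
$E=E_0\oplus\cdots\oplus E_k$ such that:
\begin{enumerate}
\item $E_0\oplus\cdots\oplus E_a$ is spanned by the monomials of degree at most $a$;
\item the component in $E_a$ of a monomial of degree $a$ has squared norm at most $c\rho^{k-2a}$,
where $c$ depends only on $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the bundle with flat frame $v,e_1,\ldots,e_N$, and let $Q$ be the Hermitian form with
matrix $\operatorname{diag}(1,-1,\ldots,-1)$. The holomorphic section $e_0=v+\sum z_je_j$ satisfies
\[ Q(e_0,e_0)=\rho>0,\qquad \nabla e_0=\sum_j dz_j\otimes e_j.\]
Thus $H_0=\C e_0$ and $H_1=e_0^\perp$ define a polarized variation of Hodge structure. The component
$e_j'$ of $e_j$ in $H_1$ has squared norm $1+|z_j|^2/\rho\le1/\rho$.

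The symmetric power $E=\Sym^kH$ is a polarized variation, with $E_a=e_0^{k-a}\Sym^aH_1$. For a
multi-index $I=(i_1,\ldots,i_N)$ of length $a\le k$, set
\[ u^I=\frac{k!}{(k-a)!}\;e_0^{k-a}e_1^{i_1}\cdots e_N^{i_N}.\]
In this frame $\nabla u^I=\sum_j dz_j\otimes u_ju^I$ for $a<k$, and $\nabla u^I=0$ for $a=k$. So $E$
is the flat bundle in the statement. Both bundles in (1) are equal to $e_0^{k-a}\Sym^aH$. The
component of $u^I$ in $E_a$ is obtained by replacing each $e_j$, $j\ge1$, with $e_j'$. Its squared
norm is therefore at most $c\rho^{k-a}\rho^{-a}$.
\end{proof}

For $U\subset S$ open, write $\sF_w(U)$ and $\sV_w(U)$ for the complexes $(F_w,D)$ and $(V_w,D'')$ of
the map $f^{-1}(U)\to U$. These are bounded complexes of fine sheaves on $S$. The second one is the
direct image of the Dolbeault resolution of the Koszul complex
\[ \mathcal K_w=\Big(\bigoplus_p\Omega_X^p\otimes\C[u]_{w-n+p},\ \sum_j u_j\,df_j\Big),\]
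whose differential is $\Oh_X$-linear. If $f$ is proper, then $\sH^i(\sV_w)=R^if_*\mathcal K_w$ is
coherent by Grauert's theorem. By Cartan's Theorem~B,
\begin{equation}\label{equ.stein}
H^i(\sV_w(U))=H^0(U,\sH^i(\sV_w))\qquad\text{for $U$ Stein.}
\end{equation}

\begin{lemma}\label{lem.limit}
Let $f\colon Y\to\ball$ be proper and let $\alpha\in\sV_w(\ball)$ be a cocycle of degree $i$. If
$\alpha=\lim D''\beta_\nu$ in $L^2_{\rm loc}$, with $\beta_\nu\in L^2_{\rm loc}$, then the germ of the
class of $\alpha$ in $\sH^i(\sV_w)_0$ is zero.
\end{lemma}

\begin{proof}
Put $\sG=\sH^i(\sV_w)$. Let $C^*$ be the complex of Fr\'echet spaces defined like $\sV_w(\ball)$, but
using forms $\beta$ with $\beta,\debar\beta\in L^2_{\rm loc}$. By the Dolbeault lemma for such forms,
$H^i(C^*)=H^0(\ball,\sG)$. Let $Z\subset C^i$ be the space of cocycles. Let $Z_m\subset Z$ consist of
those whose class has germ in $\mm^m\sG_0$, where $\mm$ is the maximal ideal of the origin.

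The subspace $Z_m$ has finite codimension. By Theorem~B it is the image of the continuous map
\[ C^{i-1}\oplus\bigoplus_{|I|=m}Z\longrightarrow Z,\qquad
(\beta,(\zeta_I))\longmapsto D''\beta+\sum_I f^I\zeta_I .\]
By the open mapping theorem it is closed. Hence $\alpha\in Z_m$ for all $m$, and we conclude by
Krull's intersection theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.strict}]
We first prove that, for all $i$ and $w$, the sequence of sheaves
\begin{equation}\label{equ.exact}
0\to\sH^i(\sF_{w-1})\to\sH^i(\sF_w)\to\sH^i(\sV_w)\to0
\end{equation}
is exact. This is local on $S$. By the long exact sequence it suffices to prove, for all $i$, either
surjectivity on the right or injectivity on the left.

Suppose that $X$ has a K\"ahler form $\omega_0$, and take a germ of $\sH^i(\sV_w)$ at a point of $S$.
Translating $f$, or rescaling $f$ and $u$ by inverse factors, does not change the complex. So we may
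assume that the point is the origin, and that the germ is represented by a cocycle $\alpha$ defined
over a neighbourhood of $\overline\ball\subset S$. On $Y=f^{-1}(\ball)$ consider the K\"ahler form
\[ \omega=\omega_0-\sqrt{-1}\,f^*\de\debar\log\rho .\]
It is complete, since $Y\to\ball$ is proper and the Bergman metric is complete. As $\overline Y$ is
compact, $\omega_0\le\omega\le c\rho^{-2}\omega_0$ for some constant $c$.

Take $k=2w+2n$, and pull back to $Y$ the variation $E$ of Lemma~\ref{lem.ball}. Reduction modulo
$(u)^{k+1}$ is a morphism from the twisted de Rham complex of $Y$ to $(A_Y^*(E),\nabla)$. Since
$k\ge w$, part (1) of the lemma shows that it restricts to isomorphisms
\[ (\sF_v(\ball),D)\cong(W_0\oplus\cdots\oplus W_v,\nabla),\qquad v\le w.\]
On the quotients we get an isomorphism $(\sV_w(\ball),D'')\cong(W_w,\nabla'')$, induced by an
isomorphism of smooth bundles.

Let $\widetilde\alpha\in W_w$ correspond to $\alpha$. The polynomial $\alpha$ has degree at most $w$ in
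$u$, and its coefficients are bounded on $Y$ with respect to $\omega_0$, hence with respect to
$\omega$. By part (2) of the lemma,
\[ |\widetilde\alpha|^2\,\omega^n\le c'\rho^{k-2w-2n}\,\omega_0^n=c'\omega_0^n .\]
Thus $\widetilde\alpha$ is square integrable. Lemma~\ref{lem.harmonic} gives a $\nabla$-closed element
$\gamma\in W_w$, which we regard as a cocycle of $\sF_w(\ball)$. By Lemma~\ref{lem.limit}, its image in
$\sH^i(\sV_w)_0$ is the germ of $\alpha$. This proves surjectivity in \eqref{equ.exact} when $X$ is
K\"ahler.

In general, after shrinking $S$, there is a proper modification $\mu\colon X'\to X$ with $X'$
K\"ahler. Let $\sF'_w$ be the complexes of $f\mu$. The composition of $\mu^*\colon\sF_w\to\sF'_w$ with
the push-forward of currents is the inclusion of $\sF_w$ into the analogous complex of currents. This
inclusion is a quasi-isomorphism, as one sees by filtering by the holomorphic degree $p$ and applying
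the Dolbeault lemma. Hence $\mu^*$ is injective on cohomology sheaves, and injectivity in
\eqref{equ.exact} passes from $f\mu$ to $f$.

It remains to take global sections over the Stein set $S$. By \eqref{equ.exact}, Theorem~B and
induction on $w$, the sheaves $\sH^i(\sF_w)$ have no higher cohomology. Since $\sF_w$ is a bounded
complex of fine sheaves, $H^i(F_w)=H^0(S,\sH^i(\sF_w))$. The theorem now follows from
\eqref{equ.exact}.
\end{proof}

\section{The period map and the relative Bogomolov--Tian--Todorov theorem}

\begin{theorem}\label{thm.period}
Let $S\subset\C^N$ be a Stein open set and let $f\colon X\to S$ be of K\"ahler type. For every $w\ge0$
there is an $L_\infty$ morphism
\[ \sP_w\colon KS_f\longrightarrow\Hom^*(H^*(F_w),H^*(V/F_w))[-1],\]
whose target has trivial differential and bracket. It sends the class of a cocycle $x$ to the
composition
\begin{equation}\label{equ.factor}
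H^*(F_w)\twoheadrightarrow H^*(V_w)\xrightarrow{\ \bi_x\ }H^*(V_{w+1})\hookrightarrow H^*(V/F_w).
\end{equation}
In particular, every obstruction to deforming $f$ acts as zero on $\bigoplus_wH^*(V_w)$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm.strict}, the spaces $H^*(F_w)$ form an increasing filtration of
$H^*(V)=\varinjlim H^*(F_w)$. Hence
\[ H^*(V_w)=H^*(F_w)/H^*(F_{w-1}),\qquad H^*(V/F_w)=H^*(V)/H^*(F_w).\]
So the first map in \eqref{equ.factor} is surjective and the last one is injective. The morphism
$\sP_w$ is given by Lemma~\ref{lem.cartan} and Proposition~\ref{prop.formal}, and \eqref{equ.factor}
holds because $\bi_x$ raises $w$ by one. Finally, $L_\infty$ morphisms are compatible with
obstructions, and the target has none.
\end{proof}

For $N=0$ these are the local period maps of \cite{FM,BM}, and the last assertion is Kodaira's
principle that cohomology annihilates obstructions.

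\begin{definition}
A \emph{Calabi--Yau map} is a map $f\colon X\to S$ of K\"ahler type such that $S$ is covered by open
sets $U$ for which some positive power of $K_X$ is trivial on $f^{-1}(U)$.
\end{definition}

\begin{theorem}\label{thm.main}
Let $f\colon X\to S$ be a Calabi--Yau map to a Stein manifold. Then $\Def_f$ is smooth. If moreover $S$
is open in $\C^N$, then $KS_f$ is homotopy abelian.
\end{theorem}

\begin{proof}
Let $S$ be open in $\C^N$, and suppose first that $X$ has a holomorphic volume form $\Omega$. It is a
cocycle of $F_0$. By \eqref{equ.pieces}, the map
\[ KS_f\to V_1,\qquad x=(\xi,g)\mapsto \bi_x\Omega=\bi_\xi\Omega+\sum_ju_j\,g_j\wedge\Omega,\]
is bijective. By \eqref{equ.chain} it satisfies $D''\bi_x\Omega=-\bi_{\delta x}\Omega$, so it is an
isomorphism in cohomology. Evaluating \eqref{equ.factor} on $[\Omega]$, we see that $\sP_0$ is injective
in cohomology. By Lemma~\ref{lem.abelian}, $KS_f$ is homotopy abelian.

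If there is no volume form, cover $S$ by balls $U$ such that $K_X$ is torsion on $f^{-1}(U)$. For each
$U$, let $\widetilde X_U\to f^{-1}(U)$ be a finite unramified cyclic cover with trivial canonical
bundle. The map $\widetilde f_U\colon\widetilde X_U\to U$ is of K\"ahler type, so $KS_{\widetilde f_U}$ is
homotopy abelian. Consider the pull-back morphisms $KS_f\to KS_{\widetilde f_U}$. As in
\eqref{equ.stein}, $H^i(KS_f)=H^0(S,R^if_*\Theta_f)$, so a nonzero class remains nonzero over some $U$.
Averaging over the covering group shows that it remains nonzero on $\widetilde X_U$. Thus
Lemma~\ref{lem.abelian} applies again.

Finally, an arbitrary Stein manifold has a closed embedding $j\colon S\to\C^N$, and by the theorem of
Docquier and Grauert it is a holomorphic retract of a neighbourhood. The map $jf$ is Calabi--Yau, so
$\Def_{jf}$ is smooth. Composition with $j$ and with the retraction exhibits $\Def_f$ as a retract of
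$\Def_{jf}$. Hence $\Def_f$ is smooth.
\end{proof}

\section{Holomorphically convex manifolds and crepant resolutions}

A \emph{crepant resolution} of a normal space $Z$ is a proper bimeromorphic map $\pi\colon X\to Z$ from
a manifold such that, locally over $Z$, some positive power of $K_X$ is trivial. Equivalently, $Z$ is
locally $\mathbb Q$-Gorenstein and $K_X=\pi^*K_Z$. We use the same definition for algebraic varieties.

A crepant resolution is a Calabi--Yau map, even if it is not projective. Indeed, by Hironaka's Chow
lemma \cite{Hir}, it is dominated locally over $Z$ by a projective resolution. Moreover
\begin{equation}\label{equ.vanishing}
R^i\pi_*\Oh_X=0\qquad\text{for }i>0.
\end{equation}
To see this, recall that the higher direct images of the canonical bundle vanish for proper
generically finite maps \cite{Tak85}, and apply this to the local cyclic covers on which $K_X$ becomes
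trivial.

\begin{theorem}\label{thm.convex}
The functor $\Def_X$ is smooth in each of the following cases:
\begin{enumerate}
\item $X$ is a holomorphically convex K\"ahler manifold, $K_X$ is torsion and $H^1(X,\Oh_X)=0$;
\item $X$ is a crepant resolution of a normal Stein space;
\item $X$ is a crepant resolution of a normal affine variety, and deformations are taken in the
category of schemes.
\end{enumerate}
\end{theorem}

\begin{proof}
In the first two cases $H^1(X,\Oh_X)=0$, and there is a Calabi--Yau map from $X$ onto a reduced Stein
space $Z$ of finite dimension: in case (1) we take the Remmert reduction. By \cite{Nar}, there is a
proper injective holomorphic map $Z\to\C^N$. It is a homeomorphism onto a closed subset, so the
composition $f\colon X\to\C^N$ is a Calabi--Yau map. Since $H^1(X,\Oh_X)=0$, holomorphic functions lift
to every infinitesimal deformation of $X$. Thus $\Def_f(B)\to\Def_X(B)$ is surjective for all $B$, and
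the smoothness of $\Def_f$ implies that of $\Def_X$.

In case (3), there is a complete obstruction theory in $H^2(X,\Theta_X)$, compatible with
analytification. Higher direct images under the proper morphism $\pi$ commute with analytification, so
$H^2(X,\Theta_X)\to H^2(X^{\rm an},\Theta_{X^{\rm an}})$ is injective. The obstructions therefore vanish
by (2).
\end{proof}

The next corollary is due to Sano \cite{Sano} when the base is a point.

\begin{corollary}
Let $X$ be a smooth variety, projective over an affine variety, with $-K_X$ relatively nef and
relatively big. Then $\Def_X$ is smooth.
\end{corollary}

\begin{proof}
Let $p\colon Y\to X$ be the total space of $K_X$, so that $K_Y$ is trivial. By the base point free
theorem, some $K_X^{-m}$ with $m>0$ is generated by finitely many sections. These are functions on $Y$.
Together with the coordinates of the base they define a proper morphism from $Y$ to an affine space,
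which is generically finite because $-K_X$ is relatively big. Its Stein factorization is a crepant
resolution, so $\Def_Y$ is smooth.

A deformation $X_B$ of $X$ induces a deformation of $Y$, the total space of $K_{X_B/B}$. The
corresponding map on obstructions is induced by the natural lifting of vector fields
$\Theta_X\to p_*\Theta_Y$. This lifting has a left inverse, given by restriction to the zero section
followed by $dp$. Hence $H^2(X,\Theta_X)\to H^2(Y,\Theta_Y)$ is injective, and the obstructions of $X$
vanish.
\end{proof}

\begin{example}
The hypothesis $H^1(X,\Oh_X)=0$ cannot be dropped in Theorem~\ref{thm.convex}(1). Let $X$ be the product
of a torus with coordinates $w_1,w_2$ and a line with coordinate $z$. The closed form
$\xi=d\overline w_1\otimes\de_z+d\overline w_2\otimes z\de_z$ has
$[\xi,\xi]=2\,d\overline w_1\wedge d\overline w_2\otimes\de_z$, which is not exact. So $X$ is obstructed,
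although the projection $X\to\C$ is not.

Holomorphic convexity cannot be dropped either. The complement of the vertex in the anticanonical cone
over the del Pezzo surface of degree $6$ has trivial canonical bundle and $H^1(\Oh)=0$. Since the vertex
has depth $3$, this complement has the same deformations as the cone, which is obstructed \cite{Alt}.

Finally, Theorem~\ref{thm.main} fails for projective targets: every embedding of manifolds is a
Calabi--Yau map, and there are obstructed smooth curves in $\proj^3$ \cite{Mum}.
\end{example}

\section{Smoothing components of singular fibres}

Every compact complex space $X_0$ has a Kuranishi family, over a germ $(\Sigma,0)$ \cite{Gra}. This
family is versal in the following sense, cf.\ \cite{Fle}. Given a deformation of $X_0$ over a germ $T$,
and a closed subgerm $T'\subset T$, every map $T'\to\Sigma$ that induces the restricted deformation
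extends to a map $T\to\Sigma$ that induces the given one.

\begin{theorem}\label{thm.component}
Let $f\colon X\to\Delta$ be a flat Calabi--Yau map to a disc. Let $(\Sigma,0)$ be the Kuranishi space of
the scheme theoretic fibre $X_0=f^{-1}(0)$, and let $\gamma\colon(\Delta,0)\to(\Sigma,0)$ be a map that
induces $f$. Then $\gamma$ lies in exactly one irreducible component $\Sigma'$ of $\Sigma$. The space
$\Sigma$ is generically reduced along $\Sigma'$, and $\Sigma'$, with its reduced structure, is nonsingular
at $0$.
\end{theorem}

The idea is that Theorem~\ref{thm.main} makes the arc $\gamma$ unobstructed. The link between
unobstructed arcs and smooth branches is due to Bourqui and Sebag \cite{BS}, and derivations along an arc
were used to study smoothing components in \cite{GL}. We give a direct argument.

\begin{proof}
Let $\Sigma\subset(\C^m,0)$ be defined by $\phi_1,\ldots,\phi_s$. Let $m-r$ be the rank of the Jacobian
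matrix of the $\phi_a$ along $\gamma$, regarded as a matrix over $\C\{t\}$. Its kernel is a direct summand
of $\C\{t\}^m$ of rank $r$. If $\theta_1,\ldots,\theta_r$ is a basis of the kernel, the vectors
$\theta_j(0)$ are therefore linearly independent.

Put $B_k=\C[v_1,\ldots,v_r]/(v)^{k+1}$. After shrinking $\Delta$, the formula
$\Gamma_1=\gamma+\sum v_j\theta_j$ defines a morphism $\Delta\times\Spec B_1\to\Sigma$. The pull-back of the
Kuranishi family is a deformation of $f$ over $B_1$. By Theorem~\ref{thm.main}, it extends to a compatible
system of deformations of $f$ over the rings $B_k$. By the fibrewise criterion, these are flat over
$\Delta\times\Spec B_k$, so they are deformations of $X_0$. By versality, $\Gamma_1$ extends to compatible
maps $\Gamma_k\colon(\Delta,0)\times\Spec B_k\to\Sigma$. In the limit we get a local homomorphism
\[ \Gamma\colon P=\C[[y_1,\ldots,y_m]]\longrightarrow\C[[t,v_1,\ldots,v_r]]\]
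that annihilates the ideal $I=(\phi_1,\ldots,\phi_s)$.

Let $\pp=\ker\Gamma$, and let $\qq$ be the kernel of $\gamma^*\colon P\to\C[[t]]$. These are prime ideals,
and $I\subset\pp\subset\qq$. Since the $\theta_j(0)$ are independent, setting $t=0$ gives a surjection
\begin{equation}\label{equ.onto}
P/\pp\longrightarrow\C[[v_1,\ldots,v_r]].
\end{equation}
Hence $\pp$ has height at most $m-r$.

On the other hand, some Jacobian minor of size $m-r$ does not lie in $\qq$. The corresponding $m-r$
equations are part of a regular system of parameters of $P_\qq$, so they generate a prime ideal
$J\subset P_\qq$ of height $m-r$. Since $J\subset IP_\qq\subset\pp P_\qq$, these three ideals coincide. It
follows that $(P/I)_\qq$ is regular, and that $\pp$ is the only minimal prime of $I$ contained in $\qq$.
Moreover $P/\pp$ is a domain of dimension $r$, so \eqref{equ.onto} is an isomorphism. This proves the
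theorem, because the irreducible components of an analytic germ correspond to those of its completion.
\end{proof}

\begin{remark}
The whole space $\Sigma$ need not be smooth: for semistable degenerations of K3 surfaces it has in general
a second component \cite{Fri83}. For the trivial family $X_0\times\Delta$, the theorem reduces to the
smoothness of the Kuranishi space of a compact Calabi--Yau manifold.
\end{remark}

\section{Rigid unfoldings of crepant resolutions}

Theorems~\ref{thm.main} and~\ref{thm.convex} concern deformations over Artin rings, and we make no general
claim about convergence. For projective crepant resolutions, however, they yield algebraic families.

\begin{theorem}\label{thm.rigid}
Let $\pi\colon X\to Z$ be a projective crepant resolution of a normal affine variety, and let
$\xi_1,\ldots,\xi_r$ generate the finite $\Oh(Z)$-module $H^1(X,\Theta_X)$. There exist a projective crepant
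resolution $\Pi\colon\sX\to\sZ$ of a normal affine variety and a morphism
$t=(t_1,\ldots,t_r)\colon\sZ\to\A^r$ with the following properties.
\begin{enumerate}
\item The morphism $t\Pi$ is smooth, the fibre of $\Pi$ over $t=0$ is $\pi$, and the Kodaira--Spencer class
of $\de/\de t_j$ at the origin is $\xi_j$.
\item $H^1(\sX,\Theta_\sX)=0$.
\item Every deformation of $X$ over $B\in\Art$ is isomorphic to the subscheme $\{t_1=a_1,\ldots,t_r=a_r\}$ of
$\sX\times\Spec B$, for suitable $a_j\in\Oh(\sZ)\otimes\mm_B$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{A formal family.} By Theorem~\ref{thm.convex}, the first order deformation $\sum t_j\xi_j$ extends to a
compatible system of deformations $X_k$ over $\C[t]/(t)^{k+1}$. Choose a closed embedding
$X\subset\proj^e\times\A^N$ with $H^1(X,\Oh_X(1))=0$, and let $c$ be its codimension. By
\eqref{equ.vanishing}, the coordinates of $\A^N$, the bundle $\Oh_X(1)$ and its sections lift compatibly to
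all the $X_k$. Put
\[ R=\C[z_1,\ldots,z_N,t_1,\ldots,t_r],\qquad \widehat R=\C[z][[t]].\]
By Grothendieck's existence theorem, the $X_k$ are the truncations of a closed subscheme
$\widehat\sX\subset\proj^e_{\widehat R}$.

All closed points of $\widehat\sX$ lie on $X$. At such a point, lift $c$ local equations of $X$ to the ideal
of $\widehat\sX$. By flatness they define every $X_k$, and so by Krull's theorem they define $\widehat\sX$.
Thus $\widehat\sX$ is defined by $c$ equations near each of its points.

\emph{Algebraization.} The subscheme $\widehat\sX$ and these local equations descend to a finitely generated
$R$-subalgebra $C\subset\widehat R$. By Popescu's theorem, in the form of approximation for henselian pairs
\cite{Stacks}, there are an \'etale $R$-algebra $R'$ with $R'/(t)=R/(t)$ and an $R$-homomorphism $C\to R'$ that
agrees with the inclusion modulo $(t)^2$. By base change we get $\sX\subset\proj^e_{R'}$, locally defined by
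$c$ equations and equal to $X_1$ modulo $(t)^2$. By the Jacobian criterion, $\sX\to\A^r$ is smooth along $X$.

We say that we \emph{shrink} when we invert in $R'$ an element congruent to $1$ modulo $(t)$. Since $\sX$ is
proper over $R'$, shrinking removes any given closed subset of $\sX$ disjoint from $X$. So we may assume that
$\sX$ is connected and smooth over $\A^r$.

Put $\sX_j=\{t_{j+1}=\cdots=t_r=0\}$, so that $\sX_0=X$ and $\sX_r=\sX$. For a vector bundle $E$ on $\sX$, the
$R'$-modules $H^1(\sX_j,E)$ are finite, and restriction gives injective maps
\[ H^1(\sX_j,E)/t_jH^1(\sX_j,E)\longrightarrow H^1(\sX_{j-1},E).\]
Induction on $j$ and Nakayama's lemma give the following principle:
\begin{itemize}
\item[$(*)$] if a set of classes in $H^1(\sX,E)$, possibly empty, restricts to generators of $H^1(X,E)$, then
after shrinking it restricts to generators of every $H^1(\sX_j,E)$.
\end{itemize}

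\emph{Proof of (1).} Let $\sZ=\Spec\Oh(\sX)$. This is a normal affine variety, finite over $R'$, and the natural
morphism $\Pi\colon\sX\to\sZ$ is projective. By $(*)$ we may assume that $H^1(\sX_j,\Oh)=0$ for all $j$. Then
$\Oh(\sZ)/(t)=\Oh(X)=\Oh(Z)$, so the fibre of $\Pi$ over $t=0$ is $\pi$. In particular $\Pi$ has a nonempty finite
fibre. Since $\Pi_*\Oh_\sX=\Oh_\sZ$, it is birational.

Choose $m>0$ such that $K_X^m$ is the pull-back of a line bundle on $Z$. Then $H^1(X,K_X^m)=0$ by
\eqref{equ.vanishing}. By $(*)$, after shrinking, all sections of $K_X^m$ lift to $K_\sX^m$. Every fibre of $\pi$
is disjoint from the zero set of one of these sections. Hence, after shrinking again, $K_\sX^m$ is trivial locally
over $\sZ$, and $\Pi$ is crepant. The Kodaira--Spencer classes are those of $X_1$.

\emph{Proof of (2).} The sequence $0\to\Theta_{\sX/\A^r}\to\Theta_\sX\to\Oh_\sX^r\to0$ gives an exact sequence
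\[ \Oh(\sZ)^r\xrightarrow{\ \kappa\ }H^1(\sX,\Theta_{\sX/\A^r})\longrightarrow H^1(\sX,\Theta_\sX)
\longrightarrow H^1(\sX,\Oh_\sX)^r=0.\]
The images under $\kappa$ of the standard basis restrict to the generators $\xi_j$ of $H^1(X,\Theta_X)$. By $(*)$,
after shrinking, $\kappa$ is surjective. Hence $H^1(\sX,\Theta_\sX)=0$.

\emph{Proof of (3).} The subschemes $\{t=a\}$ are deformations of $X$, because $t\Pi$ is smooth. We argue by
induction on the length of $B$. Let $X_B$ be a deformation, and let $J\subset\mm_B$ be a nonzero ideal with
$\mm_BJ=0$. By induction there is $a\in\Oh(\sZ)^r\otimes\mm_B$ such that $\{t=a\}$ and $X_B$ are isomorphic modulo
$J$. They differ by an element of $H^1(X,\Theta_X)\otimes J$, which can be written as $\sum b_j\xi_j$ with
$b_j\in\Oh(\sZ)\otimes J$. Replacing $a$ by $a+b$ changes the deformation by exactly this element, because the
connecting map $H^0(X,N_{X/\sX})=\Oh(Z)^r\to H^1(X,\Theta_X)$ sends the standard basis to the $\xi_j$.
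\end{proof}

Any class in $H^1(X,\Theta_X)$ can be included among the generators. In particular, every first order deformation
of a projective crepant resolution of an affine variety is tangent to an algebraic family over a smooth curve.

\begin{thebibliography}{99}

\bibitem{Alt} K.~Altmann, \emph{The versal deformation of an isolated toric Gorenstein singularity},
Invent. Math. \textbf{128} (1997).

\bibitem{BM} R.~Bandiera, M.~Manetti, \emph{Algebraic models of local period maps and Yukawa algebras},
Lett. Math. Phys. \textbf{108} (2018).

\bibitem{Bog} F.~Bogomolov, \emph{Hamiltonian K\"ahlerian manifolds}, Dokl. Akad. Nauk SSSR \textbf{243} (1978).

\bibitem{BS} D.~Bourqui, J.~Sebag, \emph{Smooth arcs on algebraic varieties}, J. Singul. \textbf{16} (2017).

\bibitem{Bri} E.~Brieskorn, \emph{Singular elements of semi-simple algebraic groups}, Actes du Congr\`es
International des Math\'ematiciens (Nice, 1970), Tome 2.

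\bibitem{CLM} K.~Chan, N.~C.~Leung, Z.~N.~Ma, \emph{Geometry of the Maurer--Cartan equation near degenerate
Calabi--Yau varieties}, J. Differential Geom. \textbf{125} (2023).

\bibitem{FP} S.~Felten, A.~Petracci, \emph{The logarithmic Bogomolov--Tian--Todorov theorem}, arXiv:2010.13656.

\bibitem{FZ} S.~Felten, M.~Zach, \emph{Log Hodge--de Rham degeneration beyond the toroidal case}, arXiv:2611.19580.

\bibitem{FM} D.~Fiorenza, M.~Manetti, \emph{A period map for generalized deformations},
J. Noncommut. Geom. \textbf{3} (2009).

\bibitem{Fle} H.~Flenner, \emph{Ein Kriterium f\"ur die Offenheit der Versalit\"at}, Math. Z. \textbf{178} (1981).

\bibitem{Fri83} R.~Friedman, \emph{Global smoothings of varieties with normal crossings},
Ann. of Math. \textbf{118} (1983).

\bibitem{Fri25} R.~Friedman, \emph{Unobstructed deformations for singular Calabi--Yau varieties}, arXiv:2506.09857.

\bibitem{FLlocal} R.~Friedman, R.~Laza, \emph{Deformations of some local Calabi--Yau manifolds}, arXiv:2203.11738.

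\bibitem{FLhigher} R.~Friedman, R.~Laza, \emph{Higher Du Bois and higher rational singularities},
Duke Math. J. \textbf{173} (2024).

\bibitem{Gra} H.~Grauert, \emph{Der Satz von Kuranishi f\"ur kompakte komplexe R\"aume},
Invent. Math. \textbf{25} (1974).

\bibitem{GL} G.-M.~Greuel, E.~Looijenga, \emph{The dimension of smoothing components},
Duke Math. J. \textbf{52} (1985).

\bibitem{Gross} M.~Gross, \emph{Deforming Calabi--Yau threefolds}, Math. Ann. \textbf{308} (1997).

\bibitem{GrossObs} M.~Gross, \emph{The deformation space of Calabi--Yau $n$-folds with canonical singularities can
be obstructed}, arXiv:alg-geom/9402014.

\bibitem{Hir} H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. \textbf{97} (1975).

\bibitem{IacPhD} D.~Iacono, \emph{Differential graded Lie algebras and deformations of holomorphic maps},
PhD thesis, arXiv:math/0701091.

\bibitem{IacBTT} D.~Iacono, \emph{On the abstract Bogomolov--Tian--Todorov theorem}, arXiv:1711.11474.

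\bibitem{IM} D.~Iacono, M.~Manetti, \emph{An algebraic proof of Bogomolov--Tian--Todorov theorem},
in: Deformation Spaces, Vieweg+Teubner, 2010.

\bibitem{KV} D.~Kaledin, M.~Verbitsky, \emph{Period map for non-compact holomorphically symplectic manifolds},
Geom. Funct. Anal. \textbf{12} (2002).

\bibitem{KKP} L.~Katzarkov, M.~Kontsevich, T.~Pantev, \emph{Bogomolov--Tian--Todorov theorems for Landau--Ginzburg
models}, J. Differential Geom. \textbf{105} (2017).

\bibitem{KN} Y.~Kawamata, Y.~Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of
degenerate Calabi--Yau varieties}, Invent. Math. \textbf{118} (1994).

\bibitem{Moc} T.~Mochizuki, \emph{$L^2$-complexes and twistor complexes of tame harmonic bundles}, arXiv:2204.10443.

\bibitem{Mum} D.~Mumford, \emph{Further pathologies in algebraic geometry}, Amer. J. Math. \textbf{84} (1962).

\bibitem{Nam} Y.~Namikawa, \emph{Flops and Poisson deformations of symplectic varieties},
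Publ. RIMS \textbf{44} (2008).

\bibitem{Nar} R.~Narasimhan, \emph{Imbedding of holomorphically complete complex spaces},
Amer. J. Math. \textbf{82} (1960).

\bibitem{Ning} H.~Ning, \emph{Deformations, local freeness, and base change for higher Du Bois singularities},
arXiv:2608.07849.

\bibitem{Sai88} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS \textbf{24} (1988).

\bibitem{Sai22} M.~Saito, \emph{Some remarks on decomposition theorem for proper K\"ahler morphisms},
arXiv:2204.09026.

\bibitem{Sano} T.~Sano, \emph{Unobstructedness of deformations of weak Fano manifolds}, Int. Math. Res. Not. (2014).

\bibitem{Sim} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem{Stacks} The Stacks Project, chapter \emph{Smoothing Ring Maps}, section \emph{Approximation for henselian
pairs}.

\bibitem{Tak85} K.~Takegoshi, \emph{Relative vanishing theorems in analytic spaces}, Duke Math. J. \textbf{52} (1985).

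\bibitem{Tak95} K.~Takegoshi, \emph{Higher direct images of canonical sheaves tensorized with semi-positive vector
bundles by proper K\"ahler morphisms}, Math. Ann. \textbf{303} (1995).

\bibitem{Tian} G.~Tian, \emph{Smoothness of the universal deformation space of compact Calabi--Yau manifolds and its
Petersson--Weil metric}, in: Mathematical Aspects of String Theory, World Scientific, 1987.

\bibitem{Tod} A.~Todorov, \emph{The Weil--Petersson geometry of the moduli space of $SU(n\ge3)$ (Calabi--Yau)
manifolds I}, Comm. Math. Phys. \textbf{126} (1989).

\bibitem{Zuc} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e
metric}, Ann. of Math. \textbf{109} (1979).

\end{thebibliography}

\end{document}
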